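\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}

\title[Resolvent kernels on algebraic homogeneous spaces]{Analytic Continuation of Resolvent Kernels on Real Algebraic Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

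\begin{document}

\begin{abstract}
Let $G$ be a connected semisimple linear Lie group and let $Z=G/H$, where $H$ is an arbitrary algebraic subgroup. More generally, $Z$ may be any real algebraic $G$-manifold. We prove that the resolvent kernel of the Casimir operator on $L^2(Z)$, taken between $K$-finite test functions, continues holomorphically through the continuous spectrum. Each $K$-type has finitely many thresholds. They are rational, and the branching there is quadratic or logarithmic. The proof determines the nature of the Plancherel measure of $Z$. On the space of infinitesimal characters it is equivalent to Lebesgue measure on a locally finite union of rational affine subspaces, and test functions have real analytic densities. In particular there is no singular continuous spectrum, the discrete series of $Z$ have real infinitesimal characters in a lattice, and only finitely many of them contain a given $K$-type. The last two statements were known for real spherical spaces.
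\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a selfadjoint differential operator on a noncompact manifold $Z$. For test functions $f$ and $g$ the matrix element
\[
 \langle (\Delta-z)^{-1}f,g\rangle
\]
is holomorphic off the spectrum. A basic question of scattering theory is whether it can be continued through the spectrum to a Riemann surface. Such a continuation excludes singular continuous spectrum, its branching points govern the decay of waves and of heat, and its poles are the resonances.

For a Riemannian symmetric space $G/K$ of noncompact type a continuation was constructed by Mazzeo and Vasy \cite{MV} and by Strohmaier \cite{St}. Strohmaier found that the kernel branches at the bottom of the spectrum like a square root when the rank is odd and like a logarithm when it is even. The singularities further out have been studied in rank one \cite{HP} and for most spaces of rank two \cite{HPP1,HPP2,HPP3}. There are also results for vector bundles over spaces of rank one \cite{Ro} and for pseudo-Riemannian hyperbolic spaces \cite{FS}. The argument of \cite{St}, like those of the later papers, starts from an explicit Plancherel formula. That formula shows that the spectral measure is Lebesgue measure on a Euclidean space times a meromorphic density, and the continuation then follows in polar coordinates. The underlying question is therefore which spaces have a spectral measure of this kind.

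Plancherel formulas exist for semisimple groups, by the work of Harish-Chandra, and for symmetric spaces \cite{De2,BS2}. The theory has been extended to real spherical spaces, on which a minimal parabolic subgroup has an open orbit \cite{DKKS}. For these spaces Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS} proved that the discrete series have real infinitesimal characters in a lattice and that a $K$-type occurs in only finitely many of them. Most homogeneous spaces are not real spherical, and then the finiteness of multiplicities on which the theory rests breaks down \cite{KO}. In that generality one has a criterion for temperedness \cite{BK} and a description of the asymptotic support of the Plancherel measure \cite{HO}. To our knowledge it has not been known whether the measure can have a singular continuous part, whether a continuous family of complementary series can occur, or whether a $K$-type can lie in infinitely many discrete series.

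We show that none of this happens, and that the picture found in \cite{St} is the general one. Let $Z$ be any real algebraic $G$-manifold, for instance $G/H$ with $H$ algebraic. No assumption of sphericity, reductivity or unimodularity is made. The joint spectral measure of the centre of the enveloping algebra is then a sum of measures with real analytic densities on affine subspaces $c+\I V$. Here $V$ is a rational subspace from a finite list and $c$ lies in a fixed lattice. Only finitely many subspaces occur for each $K$-type. Each of them contributes to the resolvent a term which behaves like the resolvent of a symmetric space of rank $\dim V$. The result covers all homogeneous vector bundles over $G/K$, all pseudo-Riemannian symmetric spaces, the regular representation on any real representation space of $G$, and tensor products and restrictions of these.

The proof uses no Plancherel formula and has three steps. First, the duality of Flensted-Jensen \cite{FJ}, which Delorme \cite{De1} used to construct multipliers, expresses the Laplace transform of the spectral measure through matrix coefficients by a semialgebraic formula. Second, the method of Atiyah \cite{At} and Bernstein and Gelfand \cite{BG} turns the measure into a contour integral of a meromorphic function with poles on rational hyperplanes. Third, we shift the contour as in the theory of Eisenstein series \cite{La,HeO,BS1}. The residues are unknown, but the fact that their sum is a measure on Hermitian infinitesimal characters forces each of them to be a measure with analytic density.

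\section{Notations and Background material}

\subsection{Algebraic $G$-manifolds}

Let $G\subset SL_n(\R)$ be a connected semisimple Lie group which is stable under the involution $\theta(\gamma)={}^t\gamma^{-1}$. Put $K=G\cap SO(n)$ and write $\fg=\fk\oplus\fp$ for the Cartan decomposition. Let $G_\C$, $K_\C$ and $U$ be the connected subgroups of $SL_n(\C)$ with Lie algebras $\fg_\C$, $\fk_\C$ and $\fu=\fk+\I\fp$. All these groups are semialgebraic sets, and $U$ is compact. We refer to \cite{BCR} for semialgebraic geometry.

A \emph{Nash manifold} is a smooth semialgebraic submanifold of a Euclidean space. A \emph{Nash $G$-manifold} is a Nash manifold $Z$ with a smooth $G$-action whose graph is semialgebraic. The real points of a smooth quasi-projective $G$-variety are an example. So is $G/H$ if $H$ is an algebraic subgroup of $G$, by Chevalley's theorem, or a subgroup of finite index in one \cite{Su}.

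After applying $q\mapsto q/\sqrt{1+|q|^2}$ we may assume that $Z$ is bounded. Its Euclidean volume element $dq$ then has finite total mass. If $J(\gamma,q)>0$ is the Jacobian of the action, then
\[
 (\pi(\gamma)f)(q)=J(\gamma^{-1},q)^{1/2}f(\gamma^{-1}q)
\]
defines a unitary representation on $L^2(Z)$. This is the representation on half-densities. If $Z$ has an invariant volume form, multiplication by a smooth positive function identifies it with the usual regular representation.

For a finite set $S$ of $K$-types, $L^2(Z)_S$ and $C_0^\infty(Z)_S$ denote the subspaces of vectors whose $K$-types lie in $S$. The second is dense in the first. Inner products are linear in the first variable.

\subsection{Infinitesimal characters}

Let $\fa\subset\fp$ be maximal abelian, let $\fb$ be maximal abelian in the centralizer of $\fa$ in $\fk$, and put $\fj=\I\fb+\fa\subset\I\fu$. Then $\fj_\C$ is a Cartan subalgebra of $\fg_\C$ and the roots are real on $\fj$. We write $W$ for the Weyl group, $\Lambda\subset\fj^*$ for the root lattice, $\alpha_1,\dots,\alpha_l$ for a set of simple roots, $\fj^+$ for the positive chamber and $\rho$ for half the sum of the positive roots. The Killing form induces a complex bilinear form $(\cdot,\cdot)$ on $\fj^*_\C$, which is positive on $\fj^*$ and rational on $\Lambda$. Real parts and complex conjugates are taken with respect to $\fj^*$.

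The involution $\theta$ permutes the roots. Together with $W$ it generates a finite group $\widetilde W$ of isometries. We put
\[
 \cH=\{\chi\in\fj_\C^*;\ \bar\chi\in\widetilde W\chi\},\qquad
 \cH_R=\{\chi\in\cH;\ |\re\chi|\le R\}.
\]
Let $\varpi(\lambda)=\prod_{\alpha>0}(\lambda,\alpha)$ and $D(h)=\sum_{s\in W}\det(s)e^{s\rho(h)}$. Weyl's normalized character
\[
 \psi_\chi(h)=\frac{\varpi(\rho)}{\varpi(\chi)}\,
 \frac{\sum_{s\in W}\det(s)e^{s\chi(h)}}{D(h)}
\]
is entire in $\chi$ and real analytic in $h\in\fj$. Its Taylor coefficients at $h=0$ are polynomials in $\chi$. If $\varpi(\partial)$ is the differential operator with $\varpi(\partial)e^\lambda=\varpi(\lambda)e^\lambda$, then
\begin{equation}\label{weyl}
 \varpi(\partial)(D\psi_\chi)=\varpi(\rho)\sum_{s\in W}e^{s\chi}.
\end{equation}

We need the following theorems of Harish-Chandra, see \cite{Kn}. An irreducible unitary representation of $G$ has an infinitesimal character $\chi\in\fj_\C^*/W$, and its $K$-finite matrix coefficients are real analytic. By the subquotient theorem $\im\chi\in W\fa^*$. Only finitely many inequivalent irreducible unitary representations have a given infinitesimal character.

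\subsection{The Laplacian and its resolvent}

A unitary representation $\pi$ on a separable Hilbert space is a direct integral $\int^\oplus\pi_\sigma\,d\sigma$ of irreducible ones. Let $\chi_\sigma$ be the infinitesimal character of $\pi_\sigma$. For vectors $v,v'$ we let $\mu_{v,v'}$ be the finite $W$-invariant measure on $\fj^*_\C$ such that
\[
 \int\phi\,d\mu_{v,v'}=\int\phi(\chi_\sigma)\langle v_\sigma,v'_\sigma\rangle\,d\sigma
\]
for bounded $W$-invariant Borel functions $\phi$. These measures form the joint spectral measure of the centre of the enveloping algebra.

Let $\Omega$ be the Casimir element of the Killing form and put $\Delta=-\pi(\Omega)$ on $L^2(Z)$. If $Z=G/H$ and the Killing form is nondegenerate on the Lie algebra of $H$, this is the Laplacian of the induced pseudo-Riemannian metric. It is essentially selfadjoint on $C_0^\infty(Z)$ \cite{NS,Po}. We use the same letter for the closure and write $R_z=(\Delta-z)^{-1}$. For $z\notin\R$ the spectral theorem gives
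\begin{equation}\label{spectral}
 \langle R_zf,g\rangle=\int\frac{d\mu_{f,g}(\chi)}{|\rho|^2-(\chi,\chi)-z}.
\end{equation}

\subsection{Rational arrangements}\label{arr}

Let $\cL$ be a finite $W$-stable set of nonzero linear forms on $\fj^*$ which are integral on $\Lambda$. The \emph{walls} of $\cL$ are the hyperplanes $\ell=k$ with $\ell\in\cL$ and $k\in\Z$. A \emph{flat} is $\fj^*$ itself or a nonempty intersection of walls. For a flat $L$ let $V_L$ be the parallel linear subspace, let $c_L$ be the point of $L$ nearest to $0$, and put $L_\C=L+\I V_L$. We call $c_L+\I V_L$ the \emph{axis} of $L$. We denote by $d\nu$ the Lebesgue measure on any translate of $\I V_L$, and by $d\nu_L$ the one on the axis. If $L$ is a point, this is the unit mass.

There are finitely many subspaces $V_L$, and only finitely many flats meet a given ball. If $L$ is defined by independent equations $\ell_i=k_i$, then $c_L=\sum k_i\ell_i^*$, where $\ell_i^*$ is the basis of $V_L^\perp$ dual to the $\ell_i$. These vectors are rational and come from a finite list. Hence there is an integer $N$ with
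\begin{equation}\label{lattice}
 c_L\in N^{-1}\Lambda,\qquad E_L:=|\rho|^2-|c_L|^2\in N^{-1}\Z
 \qquad\text{for all flats }L.
\end{equation}

A point of $L$ is \emph{regular} if every wall through it contains $L$. We let $\cM(L)$ be the space of meromorphic functions $F$ on $L_\C$ with the following property. For every bounded convex open set $B\subset L$ there is a product $Q$ of functions $\ell-k$, none of them identically zero on $L$, such that $QF$ is holomorphic and polynomially bounded on $B+\I V_L$.

Finally, $\cT$ is the algebra of entire functions on $\fj^*_\C$ which decrease rapidly on every tube $|\re\lambda|\le R$. It contains the Gaussians $e^{t(\lambda-\lambda_0,\lambda-\lambda_0)}$, $t>0$, and is stable under differentiation and under multiplication by polynomials.

\section{Analytic continuation of the resolvent kernel}

Throughout this section $Z$ is a Nash $G$-manifold. For $w\in\C\setminus[0,\infty)$ we put, using principal branches,
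\[
 k_d(w)=\begin{cases}
 (-w)^{d/2-1}& \text{if $d$ is odd or $d=0$},\\
 (-w)^{d/2-1}\log(-w)& \text{if $d\ge2$ is even}.
 \end{cases}
\]

\begin{theorem}\label{th1}
There are an integer $N$ and a number $r>0$, depending only on the $G$-manifold $Z$, with the following property. For every finite set $S$ of $K$-types there are finitely many numbers $E_j\in N^{-1}\Z$ and integers $0\le d_j\le\dim\fa$ such that for all $f,g\in C_0^\infty(Z)_S$ and $z\notin\R$
\[
 \langle R_zf,g\rangle=\sum_j\cG_j(z-E_j),\qquad
 \cG_j(w)=a_j(w)k_{d_j}(w)+b_j(w).
\]
Here $\cG_j$ is holomorphic on $\C\setminus[0,\infty)$, and $a_j$ and $b_j$ are holomorphic on $\C\setminus(-\infty,-r^2]$. If $d_j\le1$, then $a_j$ and $b_j$ are meromorphic on $\C$ and their poles are rational.
\end{theorem}

We call the $E_j$ thresholds. The theorem shows that the matrix elements continue from the upper half plane, through any real interval free of thresholds, to holomorphic functions on the whole lower half plane. Near a threshold they continue to the universal cover of a punctured disc. The $j$-th term lives on the Riemann surface of $\sqrt{z-E_j}$ if $d_j$ is odd, and on that of $\log(z-E_j)$ if $d_j$ is even and positive. In both cases the half line $(-\infty,E_j-r^2]$ is removed from the unphysical sheets. If $G$ has real rank one nothing has to be removed, and the continuation is meromorphic on the whole Riemann surface of the functions $\sqrt{z-E_j}$.

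To recover the setting of \cite{St}, let $G$ act on $Z=G$ from the right. Every test function on $G/K$ is then a $K$-invariant vector, and only one pair $(E_j,d_j)$ is needed, namely the bottom of the spectrum and the rank. Other $K$-types give the Laplacians on homogeneous vector bundles, such as the Hodge Laplacian, in arbitrary rank.

Theorem \ref{th1} comes from the following description of the spectral measure.

\begin{theorem}\label{th2}
There is a set $\cL$ as in Section \ref{arr}, depending only on the $G$-manifold $Z$, such that for all $K$-finite $f,g\in C_0^\infty(Z)$
\[
 \mu_{f,g}=\sum_LF_L\,d\nu_L .
\]
The sum runs over finitely many flats. The function $F_L\in\cM(L)$ has poles only on walls which miss $c_L$, and it is real analytic and integrable on the axis of $L$. If $f,g\in C_0^\infty(Z)_S$, then only flats with $\dim L\le\dim\fa$ and $|c_L|\le R(S)$ occur, where $R(S)$ depends only on $G$ and $S$.
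\end{theorem}

This has the following consequences for the decomposition of $L^2(Z)$.

\begin{theorem}\label{th3}
Let $\cL$ be as in Theorem \ref{th2} and $N$ as in \eqref{lattice}.
\begin{enumerate}
\item The joint spectral measure of the centre of the enveloping algebra on $L^2(Z)$ has the same null sets as the sum of the Lebesgue measures on a family of axes. In particular $\re\chi_\sigma\in N^{-1}\Lambda$ for almost every $\sigma$.
\item The operator $\Delta$ has no singular continuous spectrum. On $L^2(Z)_S$ it has finitely many distinct eigenvalues, and its absolutely continuous spectrum is a half line or empty.
\item The infinitesimal character of every irreducible subrepresentation of $L^2(Z)$ is real and lies in $N^{-1}\Lambda$. Up to equivalence only finitely many of these representations contain a given $K$-type.
\item Every eigenspace of $\Delta$ is a Hilbert direct sum of irreducible subrepresentations.
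\end{enumerate}
\end{theorem}

\section{Proof of the main results}

The proof is divided into seven propositions. The first two hold for every unitary representation. The next two use that $Z$ is algebraic, and the last three concern measures on $\fj_\C^*$.

Let $P=\exp(\I\fu)$ be the set of positive definite Hermitian matrices in $G_\C$. By Mostow's decomposition \cite{Mo} every $x\in P$ can be written uniquely as
\[
 x=bpb,\qquad b\in\exp(\I\fk),\quad p\in\exp(\fp)\subset G .
\]
Then $y:=\theta x=bp^{-1}b$. Hence $b^2y^{-1}b^2=x$, and therefore
\[
 b^2=y^{1/2}\bigl(y^{-1/2}xy^{-1/2}\bigr)^{1/2}y^{1/2}.
\]
This shows that $b$ and $p$ are real analytic and semialgebraic functions of $x$. It also gives a constant $C_0$ such that
\begin{equation}\label{bbound}
 \|b^{\pm1}\|\le e^{C_0|h|}\qquad\text{if }x=ue^hu^{-1},\ u\in U,\ h\in\fj .
\end{equation}

Let $\pi$ be a unitary representation of $G$. On $K$-finite vectors the action of $K$ extends to a rational action of $K_\C$, which we also denote by $\pi$. The operators $\pi(b)$ are symmetric. For $K$-finite $v,v'$ we define
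\begin{align*}
 m_{v,v'}(x)&=\langle\pi(p)\pi(b)v,\pi(b)v'\rangle,\\
 M_{v,v'}(h)&=\int_Um_{v,v'}(ue^hu^{-1})\,du,
\end{align*}
where $du$ is the normalized Haar measure. The function $m_{v,v'}$ is the Flensted-Jensen dual of a matrix coefficient. We give a direct proof of the property that we need.

\begin{pro}\label{mean}
For every finite set $S$ of $K$-types there is $R=R(S)$ such that the following holds for all unitary representations and all $v,v'$ with $K$-types in $S$. The measure $\mu_{v,v'}$ is carried by points $\chi\in\cH_R$ for which $|\psi_\chi(h)|\le e^{R|h|}$ on $\fj$, and
\begin{equation}\label{meanvalue}
 M_{v,v'}(h)=\int\psi_\chi(h)\,d\mu_{v,v'}(\chi).
\end{equation}
\end{pro}

\begin{proof}
By \eqref{bbound} there is $R_1$, depending only on $S$, with
\begin{equation}\label{mbound}
 |m_{v,v'}(ue^hu^{-1})|\le e^{R_1|h|}\|v\|\,\|v'\| .
\end{equation}

Suppose first that $\pi$ is irreducible with infinitesimal character $\chi$. Then $m_{v,v'}$ and $M_{v,v'}$ are real analytic. The matrix coefficient $\langle\pi(\gamma)v,v'\rangle$ extends to a holomorphic function $\tilde m$ near the identity of $G_\C$. For $k\in K$ and $p\in G$ near the identity we have
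\[
 \tilde m(kpk)=\langle\pi(p)\pi(k)v,\pi(k)^*v'\rangle .
\]
Both sides are holomorphic in $k\in K_\C$, so we may put $k=b$. Thus $m_{v,v'}=\tilde m$ near the identity of $P$, and for small $h$
\[
 M_{v,v'}(h)=\sum_{n\ge0}\frac1{n!}\langle\pi(z_n(h))v,v'\rangle,
 \qquad z_n(h)=\int_U(\Ad(u)h)^n\,du .
\]
The element $z_n(h)$ of the enveloping algebra is $U$-invariant and hence central. It acts by a scalar $e_n(\chi,h)$ which is a polynomial in $\chi$. On the finite dimensional representation of $G_\C$ with highest weight $\chi-\rho$ this scalar is the normalized trace of $h^n$. For such $\chi$, Weyl's formulas show that $e_n(\chi,h)/n!$ is the term of degree $n$ in the Taylor series of $\psi_\chi(h)$. These $\chi$ are Zariski dense, so the same holds for every $\chi$. By analyticity
\[
 M_{v,v'}(h)=\langle v,v'\rangle\psi_\chi(h)\qquad\text{for all }h\in\fj .
\]

Now take $v=v'\neq0$. By \eqref{mbound} we get $|\psi_\chi(h)|\le e^{R_1|h|}$. Choose $\varphi\in C_0^\infty(\fj)$ whose Laplace transform $\int\varphi(h)e^{-\lambda(h)}dh$ is nonzero at $\chi$ and vanishes at the other points of $W\chi$. By \eqref{weyl} the convolution of $D\psi_\chi$ with $\varpi(\partial)\varphi$ is a nonzero multiple of $e^\chi$. It follows that $|\re\chi|\le R:=R_1+|\rho|$. Moreover $\overline{m_{v,v}(x)}=m_{v,v}(\theta x)$, because $\theta$ fixes $b$ and inverts $p$. Since $\theta$ preserves $U$, this gives $\psi_{\bar\chi}=\psi_{\theta\chi}$. By \eqref{weyl} we obtain $\bar\chi\in W\theta\chi$, so $\chi\in\cH_R$.

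For general $\pi$ we have $m_{v,v'}=\int m_{v_\sigma,v'_\sigma}\,d\sigma$. The bound \eqref{mbound} for the components justifies Fubini's theorem, and the assertions follow.
\end{proof}

We write $\lambda=\sum\lambda_k\alpha_k$ for $\lambda\in\fj^*_\C$. If all $\re\lambda_k$ are large, the integral
\begin{equation}\label{defF}
 F_{v,v'}(\lambda)=\frac{\varpi(\lambda)}{(2\pi)^l\varpi(\rho)}
 \int_{\fj^+}D(h)M_{v,v'}(h)e^{-\lambda(h)}\,dh
\end{equation}
converges absolutely by \eqref{mbound}.

\begin{pro}\label{contour}
Let $\eta\in\fj^*$ have sufficiently large coordinates $\eta_k$. Then for all $W$-invariant $\phi\in\cT$
\[
 \int\phi\,d\mu_{v,v'}=\int_{\eta+\I\fj^*}\phi\,F_{v,v'}\,d\nu .
\]
\end{pro}

\begin{proof}
Put
\[
 \Psi(h)=(2\pi)^{-l}\int_{\eta+\I\fj^*}\varpi(\lambda)\phi(\lambda)e^{-\lambda(h)}\,d\nu .
\]
By Cauchy's theorem $\Psi$ does not depend on $\eta$. Hence it decays faster than any exponential and is anti-invariant under $W$. Fourier inversion gives $\int_\fj\Psi e^{\chi}\,dh=\varpi(\chi)\phi(\chi)$ for every $\chi$. Consequently
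\[
 \int_\fj\Psi D\psi_\chi\,dh=|W|\,\varpi(\rho)\,\phi(\chi),
\]
first for $\varpi(\chi)\ne0$ and then for all $\chi$ by continuity. We integrate this against $\mu_{v,v'}$ and use Proposition \ref{mean}. Since $\Psi DM_{v,v'}$ is $W$-invariant, the result is
\[
 \int\phi\,d\mu_{v,v'}=\frac1{\varpi(\rho)}\int_{\fj^+}\Psi DM_{v,v'}\,dh .
\]
Inserting the definition of $\Psi$ and exchanging the integrals proves the formula.
\end{proof}

The next statement is a semialgebraic form of the theorem of \cite{At,BG}. We include the proof because we need the poles to be independent of the amplitude. We abbreviate $\xi^{-\lambda}=\prod\xi_k^{-\lambda_k}$.

\begin{pro}\label{zeta}
Let $Y$ be a Nash manifold with volume element $dy$. Let $\xi_1,\dots,\xi_l\ge1$ and $\omega>0$ be semialgebraic functions on $Y$, and let $\Theta:Y\to\R^m$ be a bounded semialgebraic map. Assume that $\omega\,\xi^{-\lambda}$ is integrable for some $\lambda\in\fj^*$. Then there is a set $\cL$ as in Section \ref{arr} such that for every $\Phi\in C^\infty(\R^m)$ the function
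\[
 \zeta_\Phi(\lambda)=\int_Y\Phi(\Theta(y))\,\omega(y)\,\xi(y)^{-\lambda}\,dy,
\]
defined when all $\re\lambda_k$ are large, extends to an element of $\cM(\fj^*)$.
\end{pro}

\begin{proof}
Let $n=\dim Y$. Up to a null set, $Y$ is a finite disjoint union of connected pieces on which all the data are analytic and which are Nash diffeomorphic to open subsets of $\R^n$. We treat one such piece and absorb the Jacobian into $\omega$. Let $\mathcal Y$ be the graph of $(\xi,\omega,\Theta)$, and let $V$ be its Zariski closure in a product of projective lines. Then $V$ is an irreducible real variety of dimension $n$, and the boundary of $\mathcal Y$ in $V(\R)$ has smaller dimension.

By Hironaka's theorem \cite{Hi} there are a smooth projective real variety $\tilde V$, a birational morphism $\tilde V\to V$ and a simple normal crossings divisor $E\subset\tilde V$ with the following properties. The morphism is an open embedding off $E$. The divisor $E$ contains the preimage of the boundary of $\mathcal Y$, and all zeros and poles of the functions $\xi_k$ and of the form $\omega\,dy_1\wedge\dots\wedge dy_n$.

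The part $\tilde{\mathcal Y}$ of the preimage of $\mathcal Y$ which lies off $E$ is a union of components of $\tilde V(\R)\setminus E$, and its closure is compact. Near a point of this closure $\Theta$ is analytic, since its components are morphisms to the projective line which are finite there. There are also analytic coordinates $t$, centred at this point, in which $\tilde{\mathcal Y}$ is a union of orthants up to a null set and
\[
 \xi_k=u_k(t)\prod_i|t_i|^{-B_{ki}},\qquad
 \omega\,dy=u_0(t)\prod_i|t_i|^{A_i}\,dt .
\]
The $u_k$ are positive analytic functions and the exponents are integers. We have $B_{ki}\ge0$ because $\xi_k\ge1$. A partition of unity now writes $\zeta_\Phi$ as a finite sum of integrals
\[
 \int_{(0,\infty)^n}\Phi_1(t)\,u(t)^{-\lambda}\prod_it_i^{A_i+\ell_i(\lambda)}\,dt,
 \qquad \ell_i(\lambda)=\sum_kB_{ki}\lambda_k,
\]
where $\Phi_1$ is smooth and compactly supported. The forms $\ell_i$ do not depend on $\Phi$.

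If $\ell_i=0$, the integrability assumption forces $A_i\ge0$. In each of the other variables we integrate by parts $M$ times. This raises the exponent by $M$ and produces the denominator $\prod_{k=1}^M(\ell_i(\lambda)+A_i+k)$. On a given tube with bounded base the remaining integral is holomorphic if $M$ is large. It is polynomially bounded there, since the derivatives of $u^{-\lambda}$ are. We take for $\cL$ the $W$-translates of all nonzero $\ell_i$.
\end{proof}

\begin{pro}\label{mero}
There is a set $\cL$, depending only on the $G$-manifold $Z$, such that $F_{f,g}$ extends to an element of $\cM(\fj^*)$ for all $K$-finite $f,g\in C_0^\infty(Z)$.
\end{pro}

\begin{proof}
We use $\xi_k=e^{\alpha_k(h)}\in(1,\infty)$ as coordinates on $\fj^+$. Then $e^{-\lambda(h)}=\xi^{-\lambda}$, and $dh$ is a multiple of $\prod d\xi_k/\xi_k$. The matrix $e^h$ and the function $D(h)>0$ are semialgebraic in $\xi$. Haar measure on $U$ is a multiple of the Euclidean volume. On
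\[
 Y=(1,\infty)^l\times U\times Z\ni(\xi,u,q)
\]
we have the semialgebraic maps $b$ and $p$ defined by $ue^hu^{-1}=bpb$. By \eqref{bbound} there is an integer $k_0\geq1$ such that $\Xi:=(\xi_1\cdots\xi_l)^{k_0}\ge\|b\|$. Put
\[
 \omega=\frac{D(h)}{\xi_1\cdots\xi_l}\,J(p^{-1},q)^{1/2},\qquad
 \Theta=\bigl(p^{-1}q,\ q,\ b/\Xi,\ 1/\Xi\bigr).
\]
The map $\Theta$ is bounded. By the Cauchy--Schwarz inequality $\int_ZJ(p^{-1},q)^{1/2}dq\le\mathrm{vol}(Z)$, so $\omega\xi^{-\lambda}$ is integrable when the $\lambda_k$ are large. These data do not involve $f$, $g$ or their $K$-types. Let $\cL$ be the set provided by Proposition \ref{zeta}.

Choose a basis $f_i\in C_0^\infty(Z)$ of the span of the $K$-translates of $f$ and $g$. Then
\[
 m_{f,g}(bpb)=\sum_{i,j}\tau_{ij}(b)\int_Zf_i(p^{-1}q)\overline{f_j(q)}\,J(p^{-1},q)^{1/2}\,dq,
\]
where the $\tau_{ij}$ are polynomials in the real and imaginary parts of the entries of $b$. If $M$ bounds their degrees, then $\Xi^{-M}\tau_{ij}(b)$ is a polynomial in $b/\Xi$ and $1/\Xi$. The $f_i$ extend to smooth functions on the ambient Euclidean space. Therefore the integral in \eqref{defF} equals $\zeta_\Phi(\lambda-Mk_0\sum\alpha_k)$ for some smooth $\Phi$. Translation by an element of $\Lambda$ permutes the walls, so this function belongs to $\cM(\fj^*)$.
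\end{proof}

We now shift the contour, following the usual residue calculus \cite{La,HeO,BS1}. For each flat $L$ we fix an open ball $B_L\subset L$ with centre $c_L$ whose closure meets only walls through $c_L$, and a regular point $\eta_L\in B_L$. We also fix orthonormal affine coordinates $y=(y_1,y_2,\dots)$ normal to $L$ and vanishing on $L$. A \emph{residual functional on $L$} is a finite sum
\[
 I_L(\phi)=\sum_\beta\int_{\eta_L+\I V_L}(\partial_y^\beta\phi)\,F_{L,\beta}\,d\nu,
 \qquad F_{L,\beta}\in\cM(L),\quad\phi\in\cT .
\]

\begin{pro}\label{residue}
Let $L$ be a flat, $\eta\in L$ a regular point and $F\in\cM(L)$. For every multi-index $\beta$ the functional $\phi\mapsto\int_{\eta+\I V_L}(\partial_y^\beta\phi)F\,d\nu$ is a finite sum of residual functionals on flats contained in $L$.
\end{pro}

\begin{proof}
We use induction on $\dim L$. For a point there is nothing to prove. Otherwise we join $\eta$ to $\eta_L$ by a polygonal path in $L$ which has only finitely many nonregular points. We may assume that each of them is a regular point $\eta'$ of a flat $L'$ of codimension one in $L$, and that the path crosses $L'$ orthogonally there. Between these points the integral is constant by Cauchy's theorem.

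Let $y_0$ be the coordinate on $L$ which vanishes on $L'$ and is normal to it. By the residue theorem in $y_0$, the jump of the integral at $\eta'$ is
\[
 \pm2\pi\int_{\eta'+\I V_{L'}}\mathrm{Res}_{y_0=0}\bigl((\partial_y^\beta\phi)F\bigr)\,d\nu .
\]
The residue is a finite sum of terms $(\partial_{y_0}^k\partial_y^\beta\phi)F_k$, where the $F_k$ are multiples of Laurent coefficients of $F$ along $L'_\C$. On a tube with bounded base we can write $F=A/(y_0^MQ')$. Here $A$ is holomorphic and polynomially bounded, and $Q'$ is a product of functions $\ell-k$ which do not vanish identically on $L'$. Cauchy's estimates then show that $F_k\in\cM(L')$. All the derivatives of $\phi$ are normal to $L'$, so the induction hypothesis applies.
\end{proof}

It remains to compare the residual functionals with the measure. Entire functions do not determine a measure on a tube, but they do determine a measure on $\cH_R$.

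\begin{pro}\label{unique}
Let $\mu$ be a complex Radon measure of polynomial growth on $\cH_R$. If $\int\phi\,d\mu=0$ for all $\phi\in\cT$, then $\mu=0$.
\end{pro}

\begin{proof}
After multiplying $\mu$ by $e^{(\chi,\chi)}$ we may assume that it is finite. It then suffices to show that the closure $\mathcal A$ of $\cT$ in the space $C_0(\cH_R)$ of continuous functions vanishing at infinity is the whole space.

A $\widetilde W$-invariant polynomial $Q$ with real coefficients is real on $\cH$, because $\overline{Q(\chi)}=Q(\bar\chi)=Q(\chi)$. Such polynomials separate the $\widetilde W$-orbits. The functions $Q(\chi)e^{t(\chi,\chi)}$, $t>0$, thus span a real algebra to which the Stone--Weierstrass theorem applies on $\cH_R/\widetilde W$. Hence $\mathcal A$ contains all $\widetilde W$-invariant elements of $C_0(\cH_R)$.

Let $f$ be continuous with compact support, and let $\epsilon>0$. For each orbit there is $\phi\in\cT$ which agrees with $f$ on that finite set, so that $|f-\phi|<\epsilon$ on an invariant neighbourhood of it. Choose finitely many such $\phi_j$ and a subordinate invariant partition of unity $\kappa_j$ on the $\widetilde W$-saturation of the support of $f$, with $\sum\kappa_j\le1$ everywhere. Then $\sum\kappa_j\phi_j$ belongs to $\mathcal A$ and differs from $f$ by at most $\epsilon$.
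\end{proof}

\begin{pro}\label{identify}
Let $\mu$ be a finite complex measure on $\cH_R$. Suppose that
\[
 \int\phi\,d\mu=\sum_LI_L(\phi)\qquad\text{for all }\phi\in\cT,
\]
where the $I_L$ are residual functionals on finitely many distinct flats. Then $\mu=\sum_LF_L\,d\nu_L$ with $F_L=F_{L,0}$. Each $F_L$ is integrable on the axis of $L$ and has no pole along a wall through $c_L$.
\end{pro}

\begin{proof}
We use induction on the number of flats. If there are none, then $\mu=0$ by Proposition \ref{unique}. Otherwise let $L$ be one of largest dimension $d$. No other flat $L'$ in the sum contains $L$, so there is an affine function which vanishes on $L'$ but not identically on $L$. Let $\Pi$ be a high power of the product of these functions and of the equations of the walls which pass through $c_L$ and do not contain $L$. Then $\Pi$ is not identically zero on $L$, the functions $\Pi F_{L,\beta}$ are holomorphic and polynomially bounded on $B_L+\I V_L$, and
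\begin{equation}\label{isolate}
 \int\phi\,\Pi\,d\mu=I_L(\Pi\phi)\qquad\text{for all }\phi\in\cT .
\end{equation}
We shall use the Gaussians $\phi_t(\lambda)=(t/\pi)^{d/2}e^{t(\lambda-\lambda_0,\lambda-\lambda_0)}$ with $\lambda_0\in L_\C$. As $t\to\infty$ they form an approximate identity on $\lambda_0+\I V_L$.

\emph{Step 1: there are no normal derivatives.} If $M$ is large, the right hand side of \eqref{isolate} vanishes on $y_j^M\cT$. By Proposition \ref{unique} we have $y_j^M\Pi\mu=0$ for every $j$. Thus $\Pi\mu$ is carried by $L_\C$.

Suppose that $F_{L,\beta}\neq0$ for some $\beta\ne0$, and choose such a $\beta$ with $|\beta|$ maximal. We apply \eqref{isolate} to $y^\beta\phi_t$, with $\lambda_0\in\eta_L+\I V_L$. The left hand side is zero, and the right hand side tends to $\beta!\,(\Pi F_{L,\beta})(\lambda_0)$. Hence $F_{L,\beta}=0$, which is a contradiction. So only $F_L=F_{L,0}$ is present. Moving the contour to the axis gives
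\begin{equation}\label{axis}
 \int\phi\,\Pi\,d\mu=\int\phi\,\Pi F_L\,d\nu_L\qquad\text{for all }\phi\in\cT .
\end{equation}

\emph{Step 2: if the axis is not contained in $\cH$, then $F_L=0$.} For $s\in\widetilde W$ let $V_s^\pm\subset\fj^*$ be the eigenspaces of $s$ for the eigenvalues $\pm1$. They are orthogonal, and $\cH=\bigcup_s(V_s^++\I V_s^-)$. Suppose that $L_\C$ contains a point $\chi\in V_s^++\I V_s^-$. If we had $V_L\subset V_s^-$, then $\re\chi$ would be a point of $L$ orthogonal to $V_L$. It would follow that $c_L=\re\chi\in V_s^+$, and the axis would lie in $\cH$. Therefore $V_L\cap V_s^-$ is a proper subspace of $V_L$.

We conclude that on the support of $\Pi\mu$ the imaginary part $\im\chi$ lies in a finite union of proper subspaces of $V_L$. The points $\nu_0\in V_L$ whose distance from this union exceeds $R+|c_L|+1$ form a nonempty open set. For $\lambda_0=c_L+\I\nu_0$ we have
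\[
 |\phi_t(\chi)|=(t/\pi)^{d/2}\exp\bigl(t|\re\chi-c_L|^2-t|\im\chi-\nu_0|^2\bigr),
\]
so $\Pi\phi_t\to0$ uniformly on the support of $\Pi\mu$. Now \eqref{axis} gives $(\Pi F_L)(c_L+\I\nu_0)=0$. By analyticity $F_L=0$.

\emph{Step 3: the axis is contained in $\cH$.} Both sides of \eqref{axis} are now given by measures of polynomial growth on $\cH_{R'}$, where $R'=\max(R,|c_L|)$. By Proposition \ref{unique} they agree. Thus $F_L\,d\nu_L$ is the restriction of $\mu$ to the set $\{\Pi\ne0\}$. The zero set of $\Pi$ is null for $d\nu_L$, so $F_L$ is integrable on the axis.

A wall which passes through $c_L$ and does not contain $L$ meets the axis in a real hyperplane, and this hyperplane is a real form of the corresponding complex hyperplane of $L_\C$. A pole of $F_L$ along it would make $F_L$ nonintegrable near a generic point of the real hyperplane. Hence there is no such pole, and $F_L$ is holomorphic on $B_L+\I V_L$. Division by linear forms preserves polynomial bounds on smaller tubes, by the maximum principle. We may therefore move the contour and obtain $I_L(\phi)=\int\phi F_L\,d\nu_L$.

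In both cases $\mu-F_L\,d\nu_L$ is a finite measure on $\cH_R$ which satisfies the hypothesis with $L$ omitted. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\cL$ be as in Proposition \ref{mero}, and let $f,g\in C_0^\infty(Z)_S$. In Proposition \ref{contour} we choose $\eta$ regular. The measure $\mu_{f,g}$ is $W$-invariant. Averaging over $W$ gives, for every $\phi\in\cT$,
\[
 \int\phi\,d\mu_{f,g}=\frac1{|W|}\sum_{s\in W}\int_{s\eta+\I\fj^*}\phi(\lambda)F_{f,g}(s^{-1}\lambda)\,d\nu .
\]
By Propositions \ref{mero} and \ref{residue} the right hand side is a finite sum of residual functionals. By Proposition \ref{mean} the measure is carried by $\cH_{R(S)}$. Proposition \ref{identify} now yields the decomposition.

Lebesgue measures on distinct axes are mutually singular, and a nonzero analytic density vanishes only on a null set. So the axis of every flat with $F_L\ne0$ lies in the support of $\mu_{f,g}$. This gives $|c_L|\le R(S)$. It also gives $V_L\subset W\fa^*$, and hence $\dim L\le\dim\fa$.
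\end{proof}

The passage from Theorem \ref{th2} to Theorem \ref{th1} is the computation in polar coordinates of \cite{St}.

\begin{proof}[Proof of Theorem \ref{th1}]
We let $j$ run over the finitely many flats $L$ with $|c_L|\le R(S)$ and $d=\dim L\le\dim\fa$. Since $c_L\perp V_L$, we have $|\rho|^2-(\chi,\chi)=E_L+|\nu|^2$ for $\chi=c_L+\I\nu$. By \eqref{spectral} the matrix element is the sum of the functions $\cG_L(z-E_L)$, where
\[
 \cG_L(w)=\int_{V_L}\frac{F_L(c_L+\I\nu)}{|\nu|^2-w}\,d\nu .
\]
If $d=0$, this is a multiple of $k_0(w)$. If $d\ge1$, then
\[
 \cG_L(w)=\int_0^\infty\frac{u^{d/2-1}a(u)}{u-w}\,du,\qquad
 a(u)=\frac12\int_{|\nu|=1}F_L(c_L+\I\sqrt u\,\nu)\,dS(\nu).
\]
The last integral does not depend on the sign of $\sqrt u$. Its integrand can be singular only if $\I\sqrt u\,\ell(\nu)=k-\ell(c_L)\neq0$ for some $\ell\in\cL$ and $k\in\Z$. By \eqref{lattice} the right hand side is a real number of modulus at least $1/N$. Therefore $a$ is holomorphic on $\C\setminus(-\infty,-r^2]$, where
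\[
 r=\bigl(N\max_{\ell\in\cL}|\ell|\bigr)^{-1}.
\]
For $M>0$ we write
\begin{align*}
 \cG_L(w)={}&a(w)\int_0^M\frac{u^{d/2-1}}{u-w}\,du
 +\int_0^Mu^{d/2-1}\frac{a(u)-a(w)}{u-w}\,du\\
 &+\int_M^\infty\frac{u^{d/2-1}a(u)}{u-w}\,du .
\end{align*}
The second and third terms are holomorphic near $[0,M)$. The first integral is elementary. It equals $C_dk_d(w)$ plus a function holomorphic in $|w|<M$, with a constant $C_d\neq0$ independent of $M$. Hence $\cG_L-C_d\,a\,k_d$ extends holomorphically to $\C\setminus(-\infty,-r^2]$, as required.

If $d=1$, the integral defining $a$ is a sum of two terms, so $a$ is meromorphic on $\C$. Its poles are among the numbers $-(k-\ell(c_L))^2/\ell(\nu)^2$, where $\nu$ is a unit vector of the rational line $V_L$. These numbers are rational. Since $\cG_L$ and $k_1$ are holomorphic near the negative real axis, the same conclusion holds for $\cG_L-C_1\,a\,k_1$.
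\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
The $K$-finite test functions are dense in $L^2(Z)$. A $W$-invariant Borel set is therefore null for the spectral measure if and only if it is null for $\mu_{f,f}$ for all such $f$. By Theorem \ref{th2} this means that it is null for $d\nu_L$ for every flat which occurs in some $\mu_{f,f}$. Together with \eqref{lattice} this proves (1).

The function $|\rho|^2-(\chi,\chi)$ maps the Lebesgue class on an axis of positive dimension to the Lebesgue class on $[E_L,\infty)$. A flat of dimension zero gives an atom at $E_L$. Only finitely many flats occur for $L^2(Z)_S$, and (2) follows.

The infinitesimal character of an irreducible subrepresentation is an atom of the spectral measure. By (1) it is a flat of dimension zero, so it lies in $N^{-1}\Lambda$. If the representation contains a $K$-type from $S$, its infinitesimal character has norm at most $R(S)$. This leaves finitely many infinitesimal characters and hence finitely many equivalence classes, which proves (3).

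Finally, an eigenspace of $\Delta$ is the sum of the spectral subspaces of those flats of dimension zero which have a given value of $E_L$. Each of these subspaces is a direct integral of representations from finitely many equivalence classes. It is therefore a direct sum of irreducible representations, which proves (4).
\end{proof}

\section{Concluding Remarks}

Absolute continuity with respect to the measures $d\nu_L$ passes to subrepresentations, and so does part (3) of Theorem \ref{th3}. A Nash manifold for a larger group $G'\supset G$ is also a Nash $G$-manifold. Both statements therefore hold for the restriction to $G$ of any discrete series representation of an algebraic homogeneous space of $G'$. They also hold for the restriction of the degenerate principal series $L^2(G'/P')$, and for tensor products of all these representations.

Theorem \ref{th2} also determines the behaviour of the heat semigroup. For $K$-finite test functions,
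\[
 \langle e^{-t\Delta}f,g\rangle=\sum_Le^{-tE_L}\int_{V_L}e^{-t|\nu|^2}F_L(c_L+\I\nu)\,d\nu .
\]
As $t\to\infty$ each integral has a complete asymptotic expansion in the powers $t^{-\dim L/2-k}$, $k=0,1,2,\dots$

The assumption that $H$ is algebraic cannot simply be dropped. If $H$ is a cocompact lattice in $SL_2(\R)$, then $L^2(G/H)$ contains infinitely many inequivalent spherical representations, and all but finitely many of them have nonreal infinitesimal character.

Our argument does not say which flats occur for a given $Z$, and it does not compute multiplicities. When $d_j\geq2$ it also leaves open the nature of the singularities on the half lines removed in Theorem \ref{th1}. The densities $F_L$ are iterated residues of the explicit integral \eqref{defF}, so one may hope to study these questions through the geometry of the resolution used in Proposition \ref{zeta}.

\end{document}
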